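\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[T1]{fontenc}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[teo]{Example}
\newtheorem{oss}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\step}[2]{\par\medskip\noindent\underline{\it Step~#1.} \emph{#2}\par\noindent}
\newcommand{\R}{\mathbb R}
\newcommand{\Sf}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Hau}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\tV}{\widetilde V}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\mdiv}{div}

\title{On the Cheeger and isoperimetric sets in M\"obius-convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

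\begin{document}

\begin{abstract}
We study the least perimeter problem with prescribed volume in a container which becomes convex when one point is sent to infinity by a M\"obius map. Such containers include non-convex domains of $\R^n$, the convex bodies of the sphere, and the horoconvex bodies of hyperbolic space. We prove that, in every dimension and for every volume, there is a minimizer with the same convexity property as the container, and that all minimizers have it if a strictly convex potential is added. For the inverses of Euclidean convex bodies, and for spherical convex bodies, we also prove that the Cheeger set is unique. The main tool is a convexification which preserves volume and does not increase perimeter. An example shows that in hyperbolic space geodesic convexity of the container is not enough.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a compact region of the Euclidean space $\R^n$, of the sphere $\Sf^n$, or of the hyperbolic space $\Hy^n$, with $n\geq2$, and write $V$ and $P$ for volume and perimeter. A \emph{Cheeger set} of $K$ is a minimizer in
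\[
h(K):=\inf\left\{\frac{P(E)}{V(E)}:\ E\subseteq K,\ V(E)>0\right\}.
\]
An \emph{isoperimetric set} of $K$ has least perimeter among the subsets of $K$ with its volume. In both problems the part of $\de E$ lying on $\de K$ is counted. Every Cheeger set is an isoperimetric set, and the basic question for both is which geometric properties of $K$ they inherit.

For convex $K\subseteq\R^2$ the answer is complete \cite{SZ,KLR}. For convex $K\subseteq\R^n$ the Cheeger set is unique and convex, and so is the isoperimetric set of each larger volume \cite{ACC,AC}. These proofs replace the volume constraint by a Lagrange multiplier, which is not possible below the volume of the Cheeger set. The same obstruction appears in Almgren's question on the convexity of a drop in a convex potential. It is settled in the plane \cite{McC,DPG} and for small and large volumes \cite{FM,BDG}, and it is recorded as open in general in \cite{BDG}.

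Leonardi and Pratelli \cite{LP} showed that curved planar strips, although not convex, behave like convex sets in the Cheeger problem, and that general domains do not. Their theory was extended to Jordan domains without necks in \cite{LNS,LS}. It rests on the fact that free boundaries in the plane are circular arcs. In higher dimension, and in curved spaces, the results that we know for non-convex containers concern special shapes, namely tubes about curves \cite{KLV,Vl} and domains of revolution \cite{BP}.

In this paper we show that the inherited property is not tied to straight segments. Fix a point $p$, and call a set \emph{$p$-convex} if it becomes convex when $p$ is sent to infinity. We prove that every set of finite perimeter can be replaced by a $p$-convex set which has the same volume, lies in its $p$-convex hull, and has no larger perimeter. It follows that a $p$-convex container has a $p$-convex isoperimetric set of \emph{every} volume. In $\R^n$ this gives a class of non-convex domains, in all dimensions, to which the convex theory extends, including the uniqueness of the Cheeger set. Letting $p$ vary, we obtain convex isoperimetric sets in the convex bodies of $\Sf^n$, and horoconvex ones in the horoconvex bodies of $\Hy^n$. Ordinary Euclidean convexity is the case $p=\infty$.

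The convexified set is a sublevel set of the solution of a weighted $L^1$ problem over uniformly convex functions. Its optimality conditions give a comparison in the convex order; we borrow this mechanism from shape-constrained density estimation \cite{KM,DSS}. The set is approximated by intersections of balls, each ball being active on one convex cell. Inside a cell we prove an isoperimetric inequality of capillary type by the localization method of Lov\'asz and Simonovits \cite{LoSi}. The terms coming from the walls between the cells are controlled by the convex order. Conformal charts have been used before to prove concavity of eigenfunctions on horoconvex domains \cite{KST}. Our uniqueness proof is a conformal version of the comparison of nested minimizers at points with equal normals, which is used in \cite{AC,BDG}.

The paper is organized as follows. Section~\ref{sec:prel} fixes the notation, recalls three known tools, and proves an inequality on segments. Section~\ref{sec:main} contains the statements and the proofs of the main results. Section~\ref{sec:ex} is devoted to examples. The proof of a limit formula for convex functions is postponed to the Appendix.

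\section{Some preliminary results}\label{sec:prel}

\subsection{Charts and $p$-convex sets}
Choose a \emph{pole} $p$ and send it to infinity. The space minus $p$ is then identified with an open set $D\subseteq\R^n$ carrying the metric $\rho^{-2}|dx|^2$. There are four cases, and in each of them we also fix an affine function $\tau>0$ on $D$.
\begin{center}
\begin{tabular}{cllccc}
 & space & pole & $D$ & $\rho$ & $\tau$\\ \hline
(a) & $\R^n$ & $p=\infty$ & $\R^n$ & $1$ & $1$\\
(b) & $\R^n$ & $p\in\R^n$ & $\R^n\setminus\{0\}$ & $|x|^2$ & $1$\\
(c) & $\Sf^n$ & $p\in\Sf^n$ & $\R^n$ & $(1+|x|^2)/2$ & $1$\\
(d) & $\Hy^n$ & $p\in\de_\infty\Hy^n$ & $\{x_n>0\}$ & $x_n$ & $x_n$
\end{tabular}
\end{center}
The charts in (b), (c), (d) are the inversion about $p$, the stereographic projection, and the upper half-space model. A set is \emph{$p$-convex} if it is a convex subset of $D$ in the chart. Equivalently, together with any two points it contains the arc which joins them on the circle through them and $p$, and which avoids $p$. A \emph{$p$-convex body} is a compact $p$-convex set with non-empty interior. A continuous function $g$ on such a body is a \emph{(strictly) $p$-convex potential} if $\tau g$ is (strictly) convex in the chart.

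Unless otherwise stated we work in the chart, and balls, gradients, distances and convexity are the Euclidean ones. We have
\[
dV=\rho^{-n}dx\,,\qquad P(E)=\int_{\de^*E}\rho^{1-n}\,d\Hau^{n-1},
\]
and we set $d\tV:=\tau^{-1}dV$. Sets are identified up to null sets. We will use that $\rho=a|x|^2+{}$(an affine function) with $a\geq 0$, that $\rho\geq0$ on $\R^n$ when $a>0$, and that
\begin{equation}\label{theta}
\theta:=\sqrt{\rho\tau}\ \text{ is convex},\qquad \theta^2\,d\tV=\rho^{1-n}dx\,.
\end{equation}

\subsection{Three known tools}

\begin{teo}[Strassen \cite{St}]\label{strassen}
Let $\pi_1,\pi_2$ be probability measures on a compact convex set with $\int\psi\,d\pi_1\leq\int\psi\,d\pi_2$ for every continuous convex $\psi$. Then there are random vectors $X,Y$ with laws $\pi_1,\pi_2$ such that $\mathbb E[Y|X]=X$.
\end{teo}

\begin{teo}[Lov\'asz and Simonovits \cite{LoSi}]\label{loc}
Let $F_1,F_2$ be lower semicontinuous integrable functions on $\R^n$ with positive integrals. Then there are $x_0,x_1\in\R^n$ and an affine function $\ell>0$ on $(0,1)$ such that $\int_0^1F_i((1-t)x_0+tx_1)\,\ell(t)^{n-1}dt>0$ for $i=1,2$.
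\end{teo}

The third tool is the structure of the Hessian of a convex function $v:\R^n\to\R$; see \cite{AA} and \cite[Chapter~3]{AFP}. The gradient $\nabla v$ is locally $BV$, and $D^2v=\Theta\,\Delta v$, where the matrix $\Theta(\xi)$ is positive semidefinite with trace $1$. For $\Delta v$-a.e.\ $\xi$ the subdifferential $\de v(\xi)$ is either a point or a segment $[q^-,q^+]$. In the first case $\nabla v$ is approximately continuous at $\xi$. In the second case $\xi$ is a jump point with traces $q^\pm$, and $\Theta(\xi)$ is the orthogonal projection onto the direction of $q^+-q^-$.

We denote by $\Pi$ the measure on pairs $(\xi,q)$ under which $\xi$ is distributed according to $\Delta v$, and $q$ is uniformly distributed in $\de v(\xi)$. Vol'pert's chain rule says that, for $F$ of class $C^1$, the derivative of $F(\nabla v)$ is the $\xi$-marginal of $\Theta(\xi)\nabla F(q)\,\Pi$. We also recall two facts about $BV$ functions. The derivatives of two of them coincide on any Borel set where they have equal approximate limits, and $|D(F\circ u)|\leq {\rm Lip}(F)\,|Du|$.

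\subsection{An inequality on segments}
Let $I$ be a compact interval, and let $\sigma>0$ be such that $N:=I\cap(-\sigma,\sigma)$ has positive length. Let $\ell$ be affine and positive in the interior of $I$. Let $\rho(s)=as^2+{}$(an affine function) be positive on $I$, with either $a=0$ or $\rho\geq0$ on $\R$. Put
\[
m:=\ell^{n-1}\rho^{-n},\qquad \varphi:=\rho m=(\ell/\rho)^{n-1},\qquad f:=\rho-(n-1)as^2+f_0\,,
\]
where $f_0$ is any constant, and call $m(A):=\int_Am$ the mass of $A$. For a finite union of intervals $A\subseteq I$ define
\[
\E(A):=\int_Afm+\sum_\alpha(\sigma+\alpha)\varphi(\alpha)+\sum_\beta(\sigma-\beta)\varphi(\beta)\,.
\]
Here $\alpha$ and $\beta$ run over the left and the right endpoints of $A$ which are interior to $I$.

\begin{lemma}[Segment inequality]\label{segment}
With $L:=\max_I\big(|f|+n\rho+(n-1)|I|\,|\rho'|\big)$, one has
\[
\E(A)\geq\int_Nfm-L\,|m(A)-m(N)|\,.
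\]
\end{lemma}

\begin{proof}
The first three steps show that, if $A=(\alpha,\beta)\subseteq I$ and $J=(t_1,t_2)\subseteq N$ have the same mass, then
\begin{equation}\label{two}
(\sigma+\alpha)\varphi(\alpha)+(\sigma-\beta)\varphi(\beta)+\int_Afm\geq\int_Jfm\,.
\end{equation}
By continuity we may assume for this purpose that $\ell$ is non-constant and positive on $I$, and that $\rho>0$ on $\R$ if $a>0$.

\step{I}{Let $\bar s$ be the midpoint of $J$, and $\bar f:=\rho-(n-1)a(s-\bar s)^2$. Then}
\begin{equation}\label{slide}
G(\alpha,\beta):=(\alpha-t_1)\varphi(\alpha)+(t_2-\beta)\varphi(\beta)+\int_\alpha^\beta\bar fm\ \geq\ \int_J\bar fm=G(t_1,t_2)\,.
\end{equation}
This claim is invariant under translations and reflections of the line, and under multiplication of $\ell$ by a constant. So we may use a coordinate $x>0$ in which $\ell=x$ and $\rho=ax^2+\gamma x+k$. Then
\begin{equation}\label{phiprime}
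\varphi'=(n-1)(k/x-ax)\,m\,.
\end{equation}
Calling $\bar x$ the midpoint of $J$ and integrating $((x-\bar x)\varphi)'$, we find
\[
G(\alpha,\beta)=\frac{t_2-t_1}2\big(\varphi(\alpha)+\varphi(\beta)\big)+(n-1)\int_\alpha^\beta\Big[\bar x\Big(ax+\frac kx\Big)-k-a\bar x^2\Big]m\,.
\]
Slide the interval at constant mass, by $\dot\alpha=1/m(\alpha)$ and $\dot\beta=1/m(\beta)$. Then
\[
\dot G=(n-1)(k-a\alpha\beta)\Big(\frac{t_2}\beta-\frac{t_1}\alpha\Big),\qquad
\Big(\log\frac\beta\alpha\Big)^{\displaystyle\cdot}=\Big(\frac{\rho(\beta)}\beta\Big)^n-\Big(\frac{\rho(\alpha)}\alpha\Big)^n ,
\]
and the last quantity has the sign of $a\alpha\beta-k$. Hence $\dot G$ has the sign of the derivative of $\big(\log(\beta/\alpha)-\log(t_2/t_1)\big)^2$. This proves \eqref{slide} whenever $k-a\alpha\beta$ does not change sign between $A$ and $J$, because then $\beta/\alpha$ is monotone. In particular we are done if $a=0$.

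If $a>0$, then $k>0$. The involution $x\mapsto x^*:=k/(ax)$ of $(0,\infty)$ preserves $\varphi$, the measure $m\,dx$, the function $G$, and the ratio of the endpoints of an interval. Applying it to $A$ or to $J$ if necessary, we may assume that both satisfy $a\alpha\beta\leq k$. The intermediate intervals then satisfy this too, and the same argument applies.

\step{II}{If $B,B'\subseteq I$ have the same mass and lie on opposite sides of a point $\xi\in I$, then}
\begin{equation}\label{spread}
(n-1)a\,\Big|\int_Bsm-\int_{B'}sm\Big|\leq\varphi(\xi)\,.
\end{equation}
We may assume $a>0$, use the coordinate $x$, and let $B$ be on the right. Let $\xi_1\leq\xi_2$ be the points $\xi,\xi^*$ in increasing order. Since $\varphi(\infty)=0$, formula \eqref{phiprime} and the involution give
\[
\frac{\varphi(\xi)}{(n-1)a}=\int_{\xi_2}^\infty(x-x^*)m=\int_{\xi_2}^\infty(x-\xi^*)m+\int_0^{\xi_1}(\xi^*-x)m\,.
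\]
The last two integrals are at least $\int_B(x-\xi^*)m$ and $\int_{B'}(\xi^*-x)m$, respectively. This gives \eqref{spread}.

\step{III}{Proof of \eqref{two}.}
Put $\Delta:=\int_Asm-\int_Jsm$. We have $f=\bar f-2(n-1)a\bar ss+{\rm const}$ and $2\bar s=(\sigma+t_1)-(\sigma-t_2)$. By \eqref{slide}, the left side of \eqref{two} exceeds the right side by at least
\[
(\sigma+t_1)\big[\varphi(\alpha)-(n-1)a\Delta\big]+(\sigma-t_2)\big[\varphi(\beta)+(n-1)a\Delta\big].
\]
If $\Delta>0$, then $\alpha$ separates $A\setminus J$ from $J\setminus A$. If $\Delta<0$, then $\beta$ does. By Step~II both brackets are non-negative.

\step{IV}{The case $m(A)\leq m(N)$.}
A component of $A$ which reaches an endpoint of $I$ lying in $[-\sigma,\sigma]$ is contained in $\overline N$. It contributes to $\E(A)$ at least the integral of $fm$ over itself. Remove these components from $N$, and match the other components of $A$ with disjoint subintervals of what remains, of equal masses. Each of these components contributes at least the left side of \eqref{two}, because the term omitted at an endpoint of $I$ outside $[-\sigma,\sigma]$ is non-positive. Hence $\E(A)\geq\int_{N'}fm$ for some $N'\subseteq N$ with $m(N')=m(A)$, and the claim follows.

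\step{V}{The case $m(A)>m(N)$.}
If $I$ extends beyond $\sigma$, replace $A$ by $A\cap\{s<\xi\}$ and let $\xi$ decrease from the right endpoint of $I$ to $\sigma$. The energy can only jump downwards in this process. While $\xi\in A$, its derivative with respect to $\xi$ is
\[
\Big[f-\rho-(n-1)(\xi-\sigma)\Big(\frac{\rho\ell'}\ell-\rho'\Big)\Big]m\geq-Lm\,,
\]
since $(\xi-\sigma)\ell'=\ell(\xi)-\ell(\sigma)\leq\ell(\xi)$. The same can be done on the left. So we can reduce the mass to $m(N)$ while increasing $\E$ by at most $L(m(A)-m(N))$, and then apply Step~IV.
\end{proof}

\section{Cheeger and isoperimetric sets in $p$-convex bodies}\label{sec:main}

Our main result holds in each of the cases (a)--(d).

\begin{teo}[Convexification]\label{main}
Let $K$ be a $p$-convex body, and let $E\subseteq K$ have finite perimeter and positive volume. There is a $p$-convex set $M\subseteq K$ such that
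\[
V(M)=V(E)\,,\qquad P(M)\leq P(E)\,,\qquad \int_Mg\,dV\leq\int_Eg\,dV
\]
for every $p$-convex potential $g$ on $K$. If the last inequality is an equality for one strictly $p$-convex $g$, then $E=M$.
\end{teo}

We apply it to the problem
\begin{equation}\label{pb}
\min\Big\{P(E)+\int_Eg\,dV:\ E\subseteq K,\ V(E)=V_0\Big\},\qquad 0<V_0<V(K)\,.
\end{equation}
Its solutions exist by compactness in $BV$, and for $g=0$ they are the isoperimetric sets. Recall also that the union of two Cheeger sets is a Cheeger set, so that there is a \emph{maximal} one.

\begin{teo}\label{iso}
Let $K$ be a $p$-convex body and $g$ a $p$-convex potential. For every $V_0$, problem \eqref{pb} has a $p$-convex solution. If $g$ is strictly $p$-convex, then all solutions are $p$-convex. Moreover, the maximal Cheeger set of $K$ is $p$-convex.
\end{teo}

A compact subset of $\Hy^n$ is \emph{horoconvex} if it is an intersection of closed horoballs or, equivalently, if it contains every horocyclic arc joining two of its points.

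\begin{teo}\label{forms}
Let $K$ be a geodesically convex body contained in an open hemisphere of $\Sf^n$, or a horoconvex body of $\Hy^n$. Then, for every volume, $K$ has an isoperimetric set which is geodesically convex in the first case, and horoconvex in the second. The maximal Cheeger set has the same property.
\end{teo}

\begin{teo}\label{unique}
Let $K$ be a $p$-convex body in case {\rm(b)} or {\rm(c)}; for instance, a geodesically convex body in an open hemisphere. Then $K$ has a unique Cheeger set $C$. For every $V_0\in[V(C),V(K))$ the isoperimetric set of volume $V_0$ is unique and $p$-convex, and these sets are nested.
\end{teo}

\begin{oss}
The analogue of Theorem~\ref{unique} in case (a) is the theorem of \cite{ACC,AC}. In that case Theorem~\ref{iso} also answers Almgren's question for the isotropic perimeter and a coercive, strictly convex potential, since minimizers are bounded (see \cite[Theorem~2.1]{BDG}). Below the Cheeger volume and with $g=0$, we prove that a $p$-convex minimizer exists; we do not prove that every minimizer is $p$-convex, nor any uniqueness. Anisotropic perimeters are not covered.
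\end{oss}

We first deduce the last three theorems from Theorem~\ref{main}. We then prove two key lemmas, and we close the section with the proof of Theorem~\ref{main}.

\begin{proof}[Proof of Theorem~\ref{iso}]
If $E$ solves \eqref{pb}, then so does the set $M$ of Theorem~\ref{main}, and $\int_Mg\,dV=\int_Eg\,dV$. This gives the first two claims. If $E$ is the maximal Cheeger set, then $M$ is a Cheeger set with the same volume, so $M=E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{forms}]
In each case we find a family of poles for which $K$ is $p$-convex, and one function $g_0$ which is a strictly $p$-convex potential for all of them.

Let $K\subseteq\{y\in\Sf^n:\ y\cdot o>0\}$ and $p\in-K$. For any $e\in\Sf^n$, the function $y\cdot e$ reads $\chi_e/\rho$ in the chart, where $\chi_e=\frac12(p\cdot e)|x|^2+{}$(an affine function). If the hemisphere $\{y\cdot e\geq0\}$ contains $K$, then $p\cdot e\leq0$ and $\chi_e$ is concave. Hence $K$ is $p$-convex. The function $g_0:=1/(y\cdot o)=\theta^2/\chi_o$ is strictly convex in the chart, because $\theta$ is strictly convex and $\chi_o$ is positive and concave on $K$.

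In $\Hy^n$ we use all the ideal poles. Horoballs are balls or half-spaces in every upper half-space model, so $K$ is $p$-convex. Let $g_0$ be the hyperbolic cosine of the hyperbolic distance from a fixed point $o=(o',o_n)$. Then $\tau g_0=(|x'-o'|^2+x_n^2+o_n^2)/(2o_n)$ is strictly convex.

Among the isoperimetric sets of a given volume, choose $E$ which minimizes $\int_Eg_0\,dV$. By Theorem~\ref{main}, $E$ is $p$-convex for all the above poles, and by Theorem~\ref{iso} so is the maximal Cheeger set. Take the closed representative of either set, and two of its points $y_1,y_2$. On the sphere, the choice $p=-y_1$ shows that the set contains the minimizing geodesic from $y_1$ to $y_2$. In $\Hy^n$, a horocyclic arc from $y_1$ to $y_2$ is a straight segment in the chart whose pole is the ideal point of the horocycle, so it is contained in the set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unique}]
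Fix $\kappa\geq h(K)$. We claim that $\mathcal J:=P-\kappa V$ has exactly one minimizer of positive volume among the subsets of $K$. By submodularity there is a maximal minimizer $E_1$, which is convex by Theorem~\ref{main}. Suppose there is another one, with smaller positive volume. Its convexification is then a convex minimizer $E_0\subsetneq E_1$.

\step{I}{A curvature inequality.}
Here $\rho=a|x|^2+{\rm const}$, with $a>0$ and a non-negative constant. The first variation of $\mathcal J$ at a smooth set, with Euclidean mean curvature $H$ (the sum of the principal curvatures) and outer normal $\nu$, has density
\[
\rho^{-n}(\rho H-A)\,,\qquad A(x,\nu):=\kappa+2a(n-1)\,x\cdot\nu\,.
\]
Let $S_i$ be the support function of $E_i$. At almost every unit vector $\nu$ it is twice differentiable. Let $x_i(\nu)=\nabla S_i(\nu)$ be the corresponding boundary point, and let $r_i(\nu)$ be the restriction of $D^2S_i(\nu)$ to $\nu^\perp$. For every matrix $r>r_i(\nu)$, a paraboloid with curvature matrix $r^{-1}$ touches $E_i$ strictly from outside at $x_i(\nu)$.

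Suppose that $\rho\tr r^{-1}>A$ at that point. Then the translates of the paraboloid foliate a neighborhood, with $\rho H>A$ there. By the divergence theorem for their unit normal, cutting a small cap off $E_i$ along one of them decreases $\mathcal J$, which is impossible. Therefore, almost everywhere, $r_i>0$, $A(x_i,\nu)>0$, and
\begin{equation}\label{curv}
\Gamma(r_i)\geq\Phi(x_i,\nu)\,,\qquad\text{where}\quad \Gamma(r):=\frac1{\tr r^{-1}}\,,\quad \Phi(x,\nu):=\frac{\rho(x)}{A(x,\nu)}\,.
\end{equation}
The function $\Gamma$ is concave and increasing, and $\Phi(\cdot,\nu)$ is convex on $\{A>0\}$. Moreover, $\Phi(\cdot,\nu)$ is strictly convex on every segment along which $x\cdot\nu$ is not constant. Indeed, $|x|^2/A$ is affine along a segment only if $x/A$ is constant along it, and this forces $x\cdot\nu$ to be constant because $\kappa>0$.

\step{II}{Interpolation.}
Average $S_0$ and $S_1$ over the rotations $\delta$-close to the identity, with a smooth kernel. Condition \eqref{curv} is invariant under rotations, and the singular part of $D^2S_i$ is non-negative. By Jensen's inequality we obtain smooth convex bodies $E_0^\delta\subseteq E_1^\delta$ in $D$ which satisfy \eqref{curv} everywhere. In particular their principal radii are bounded below, uniformly in $\delta$.

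Consider $(1-t)E_0^\delta+tE_1^\delta$, with boundary points $x_t^\delta$ and matrices $r_t^\delta$. We have
\[
\Gamma(r_t^\delta)\geq\bar\Phi_t^\delta:=(1-t)\Phi(x_0^\delta,\nu)+t\Phi(x_1^\delta,\nu)\geq\Phi(x_t^\delta,\nu)\,.
\]
Integrating the first variation in $t$, we get, with $c>0$ independent of $\delta$,
\[
\mathcal J(E_0^\delta)-\mathcal J(E_1^\delta)\geq c\int_0^1\!\!\int_{\Sf^{n-1}}\Big(\frac1{\Phi(x_t^\delta,\nu)}-\frac1{\bar\Phi_t^\delta}\Big)(S_1^\delta-S_0^\delta)\,d\nu\,dt\,.
\]
As $\delta\to0$ the left side tends to $0$. The integrand is non-negative, and it converges almost everywhere to a function which is positive on the non-empty open set $\{S_1>S_0\}$. This contradicts Fatou's lemma, and the claim is proved.

\step{III}{Conclusion.}
Call $E(\kappa)$ the unique minimizer of positive volume. Then $E(h(K))$ is the unique Cheeger set. By submodularity $E(\kappa)$ increases with $\kappa$. Its volume is continuous in $\kappa$ by compactness and uniqueness, and it tends to $V(K)$ by comparison with $K$. So every $V_0\in[V(C),V(K))$ equals $V(E(\kappa))$ for some $\kappa$. An isoperimetric set of that volume minimizes $P-\kappa V$, hence it coincides with $E(\kappa)$.
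\end{proof}

We turn to the key lemmas. Fix a convex body $Q\subseteq D$ and a number $r_0>0$. For a ball $B=B_R(c)$ we set
\[
z_B:=\frac{x-c}R\,,\qquad d_B:=\rho^n\mdiv(\rho^{1-n}z_B)=\frac{n\rho}R-(n-1)\,z_B\cdot\nabla\rho\,.
\]
If $B$ meets $Q$ and $R\geq r_0$, then $z_B$ and $d_B$ are bounded near $Q$ by constants depending only on $Q$ and $r_0$. The first lemma is an isoperimetric inequality in a convex cell, in which the field $z_B$ prescribes the contact angles with the walls.

\begin{lemma}[Cell inequality]\label{cell}
There is $\Lambda=\Lambda(Q,r_0)$ with the following property. Let $C\subseteq Q$ be a convex body, and let $B$ be an open ball of radius $R\geq r_0$. Let $u$ be smooth with $0\leq u\leq1$, and let $\mu$ be continuous and positive with $\mu\geq u$. If $V(B\cap C)=\int_C\mu\,dV$, then $|d_B|\leq\Lambda$ on $Q$ and
\begin{equation}\label{cellineq}
\int_C\Big[\rho\,\big(|\nabla u|+z_B\cdot\nabla u\big)+(u-\chi_B)(d_B-\Lambda)+2\Lambda u(1-u)\Big]dV\geq0\,.
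\end{equation}
\end{lemma}

\begin{proof}
Choose $\Lambda$ so large that $|d_B|+\big(n\rho+(n-1)\diam Q\,|\nabla\rho|\big)/r_0\leq\Lambda$ on $Q$, for all balls of radius at least $r_0$ which meet $Q$. Suppose that \eqref{cellineq} fails. For small $\eta>0$, put $\mu':=(1-\eta)\mu$. Then the functions
\begin{align*}
F_1&:=(\chi_B-\mu')\,\rho^{-n},\\
F_2&:=-\Big[\rho\,\big(|\nabla u|+z_B\cdot\nabla u\big)+(u-\chi_{\overline B})(d_B-\Lambda)+2\Lambda u(1-\mu')_+\Big]\rho^{-n}
\end{align*}
have positive integrals over $C$. Replace each $F_i$ by $\min\{F_i,0\}$ on $\de C$, and by $0$ outside $C$. The resulting functions are lower semicontinuous, so Theorem~\ref{loc} applies.

The segment it provides is not a point. Indeed, $F_1>0$ at a point forces the point to lie in $B$, where $|z_B|<1$ and hence $F_2\leq0$. The segment also meets $\inte C$. Let $I$ be its intersection with $C$, parametrized by the arclength $s$ measured from the projection of the center $c$ onto the line. Since $\int_IF_1\ell^{n-1}>0$, the line meets $B$ in an interval $(-\sigma,\sigma)$ and, in the notation of Lemma~\ref{segment},
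\begin{equation}\label{massN}
m(N)>\int_I\mu'm>0\,.
\end{equation}

Along the line, the component of $x-c$ orthogonal to it is constant, of length $\sqrt{R^2-\sigma^2}$. The orthogonal component of $\nabla\rho$ is constant as well. Therefore
\[
R\,\big(|\nabla u|+z_B\cdot\nabla u\big)\geq\sigma|u'|+su',\qquad f:=Rd_B=\rho-(n-1)as^2+{\rm const}\,.
\]
For $A_t:=I\cap\{u>t\}$, the coarea formula gives
\[
\int_I\big[\rho\,(\sigma|u'|+su')+uf\big]m=\int_0^1\E(A_t)\,dt\,.
\]
Put $\delta_t:=m(A_t)-m(N)$. The constant $L$ of Lemma~\ref{segment} is at most $\Lambda R$, and $|\delta_t|=2(\delta_t)_+-\delta_t$. Hence
\[
\E(A_t)-\int_Nfm-\Lambda R\,\delta_t+2\Lambda R\,(\delta_t)_+\geq0\,.
\]
By \eqref{massN}, $(\delta_t)_+\leq\int_{A_t}(1-\mu')_+m$. Integrating in $t$, we obtain $\int_IF_2\ell^{n-1}\leq0$, a contradiction.
\end{proof}

Consider now a function $w=|x|^2/2+v$ with $v$ convex, such that $M=\{w<0\}$ contains a ball of radius $r_0$. For $q\in\de v(\xi)$, let $\ell_q$ be the supporting affine function of $v$ with slope $q$. Let $F_q:=\{v=\ell_q\}$, and call it the \emph{leaf} of $q$. The set $B_q:=\{|x|^2/2+\ell_q<0\}$ is a ball with center $-q$. It contains $M$, so its radius satisfies $R(q)\geq r_0$. We write $z_q:=z_{B_q}$ and, for almost every $x$,
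\begin{equation}\label{zd}
z(x):=z_{\nabla v(x)}(x)=\frac{\nabla w}{\sqrt{|\nabla w|^2-2w}}\,,\qquad d(x):=d_{B_{\nabla v(x)}}(x)\,.
\end{equation}
If $v$ is piecewise affine, the measure $\omega$ in the next lemma is concentrated on the walls between the cells.

\begin{lemma}[Wall inequality]\label{wall}
Let $v$ be convex and integrable on $\inte Q$. Assume that $M=\{w<0\}$ contains a ball of radius $r_0$ and that $\overline M\subseteq\inte Q$. Let $\mu$ be continuous and positive on $Q$, and assume that
\begin{equation}\label{order}
\int_M\psi\,d\tV\leq\int_Q\psi\mu\,d\tV\quad\text{for every continuous convex $\psi$ on $Q$},
\end{equation}
and that the two sides are equal for $\psi=v$. Then $v$ extends to a Lipschitz convex function on $\R^n$ such that, near $Q$, the distribution
\[
\omega:=\mdiv(\rho^{1-n}z)-d\cdot V
\]
is a non-negative measure, and
\[
\omega(M)\leq\int_Q\mu\,d\omega\,,\qquad\omega(Q)\leq C(Q,r_0)\,.
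\]
\end{lemma}

\begin{proof}
We divide the proof into five steps.

\step{I}{Mass moves along the leaves.}
By Theorem~\ref{strassen} there are $X,Y$ with $\mathbb E[Y|X]=X$, whose laws are $\chi_M\tV$ and $\mu\tV$, normalized. For $q=\nabla v(X)$ we have $\mathbb E\,\ell_q(Y)=\mathbb E\,v(X)=\mathbb E\,v(Y)$. So $Y\in F_q$ almost surely, and then $\nabla v(Y)=\nabla v(X)$ almost surely. By Jensen's inequality, for any bounded Borel family $\Psi_q$ of convex functions on $Q$,
\begin{equation}\label{leaforder}
\int_Q(\mu-\chi_M)(y)\,\Psi_{\nabla v(y)}(y)\,d\tV(y)\geq0\,.
\end{equation}
Since $\mu>0$, almost every point of $Q$ lies in a leaf which meets $M$. Thus $v$ is the maximum of the compact family of affine functions which support it at points of $\overline M$. We use this maximum as the extension. Then, at every $\xi\in\R^n$, the leaves of the extreme points of $\de v(\xi)$ meet $\overline M$.

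\step{II}{A formula for $\omega$.}
We have $z=Z(w,\nabla w)$, where $Z(w,\zeta)=\zeta/\sqrt{|\zeta|^2-2w}$. Its derivatives are $Z_w=z/R^2$ and $Z_\zeta=({\rm Id}-z\otimes z)/R$, so that $Z_w\cdot\nabla w+\tr Z_\zeta=n/R$. Since $D^2w={\rm Id}+D^2v$, the chain rule shows that $\omega$ is the $\xi$-marginal of
\begin{equation}\label{omega}
\rho(\xi)^{1-n}\,\frac{1-\langle\Theta(\xi)z_q(\xi),z_q(\xi)\rangle}{R(q)}\;\Pi(d\xi,dq)\,.
\end{equation}

\step{III}{For every bounded Borel field $q\mapsto A(q)$ of positive semidefinite matrices,}
\begin{equation}\label{psd}
\int\tr\big(A(q)\Theta(\xi)\big)\,(\mu\chi_Q-\chi_M)(\xi)\,\rho(\xi)^{1-n}\,d\Pi\geq0\,.
\end{equation}
It is enough to treat $A(q)=\alpha(q)\,e\otimes e$, with $\alpha\geq0$ continuous and $e$ a fixed unit vector. Indeed, this case says that the $q$-marginal of $\Theta\,(\mu\chi_Q-\chi_M)\rho^{1-n}\Pi$ is a positive semidefinite matrix-valued measure.

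Let $\bar\alpha(q,q')$ be the average of $\alpha$ on the segment $[q,q']$. For $t>0$ define
\[
\Psi^t_q(y):=\sup_{q'}\ \bar\alpha(q,q')\Big[\ell_{q'}(y)-\ell_q(y)+t\,\theta(y)\big((q'-q)\cdot e\big)_+\Big],
\]
where $q'$ runs over all subgradients of $v$. This function is convex in $y$ because $\theta$ is convex, so \eqref{leaforder} applies. For $y\in F_q$ we have $\ell_{q'}(y)\leq\ell_q(y)$, and hence
\[
\Psi^t_q(y)=\sup_{q'}\ \bar\alpha(q,q')\,(\ell_{q'}-\ell_q)\big(y+t\theta(y)e\big)\,.
\]
By Lemma~\ref{limit} in the Appendix, as $t\to0$ the measures $2t^{-2}\Psi^t_{\nabla v(y)}(y)\,dy$ converge weakly to the $\xi$-marginal of $\theta^2\alpha(q)\langle\Theta e,e\rangle\Pi$. Since $Q$ is closed and $M$ is open, \eqref{leaforder} and \eqref{theta} give \eqref{psd} in the limit.

\step{IV}{Let $\mathcal S:=\de v(\overline M)$, and choose a Borel map $\hat x(q)\in F_q\cap\overline M$ on $\mathcal S$. For $\Pi$-a.e.\ $(\xi,q)$, either $q\in\mathcal S$ and $\Theta(\xi)(\hat x(q)-\xi)=0$, or $q\notin\mathcal S$ and $\langle\Theta z_q(\xi),z_q(\xi)\rangle\leq1$.}
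Suppose first that $\de v(\xi)=[q^-,q^+]$ and that $q$ is interior to this segment. Then $F_q$ lies in the hyperplane $\Sigma=\{\ell_{q^+}=\ell_{q^-}\}$, and $\Theta(\xi)$ is the projection onto the normal to $\Sigma$. This settles the case $q\in\mathcal S$. In general, $\Sigma$ separates $F_{q^+}$ from $F_{q^-}$, and both leaves meet the convex set $\overline M$. So $\Sigma$ contains a point $y\in\overline M\subseteq\overline{B_q}$, and $|\Theta z_q(\xi)|=|\Theta z_q(y)|\leq1$.

Now consider the points where $\de v(\xi)=\{q\}$. For them $q\in\mathcal S$ by Step~I, and we put $y(\xi):=\hat x(q)-\xi$. Given $\eta>0$, split these points into countably many Borel sets $T$ of diameter at most $2\eta$, on each of which $|y-y_0|\leq\eta$ for some fixed vector $y_0$. Let $\xi,\xi'\in T$ have slopes $q,q'$. Since $q\in\de v(\xi+y(\xi))$, monotonicity gives $(q-q')\cdot(\xi+y(\xi)-\xi')\geq0$. Exchanging the two points, we deduce that
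\[
|(q-q')\cdot y_0|\leq3\eta\,|q-q'|\,.
\]
Thus $y_0\cdot\nabla v=F(\nabla v)$ on $T$, for some $3\eta$-Lipschitz function $F$ on $\R^n$. By the locality of $BV$ derivatives, $|\Theta y_0|\leq3\eta$, and hence $|\Theta y|\leq4\eta$, at $\Delta v$-almost every point of $T$. Letting $\eta\to0$ concludes the step.

\step{V}{Conclusion.}
For $q\in\mathcal S$, the vector $\hat z(q):=z_q(\hat x(q))$ has norm at most $1$. Define
\[
A(q):=\frac{{\rm Id}-\hat z(q)\otimes\hat z(q)}{R(q)}\quad\text{if } q\in\mathcal S\,,\qquad A(q):=0\quad\text{otherwise}.
\]
These matrices are positive semidefinite. By Step~IV, the fraction in \eqref{omega} is at least $\tr(A(q)\Theta(\xi))\geq0$, with equality when $q\in\mathcal S$, and in particular when $\xi\in M$. So $\omega\geq0$, and \eqref{psd} gives $\omega(M)\leq\int_Q\mu\,d\omega$. Finally, test $\omega$ with a fixed cut-off function equal to $1$ on $Q$. The bounds on $z$ and $d$ give the bound on $\omega(Q)$.
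\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix convex bodies $K_1,Q\subseteq D$ with $K\subseteq\inte K_1$ and $K_1\subseteq\inte Q$.

\step{I}{Reduction to smooth functions.}
Let $u\in C^\infty_c(\inte K_1)$ satisfy $0\leq u\leq1$ and $\int u\,dV\geq V(E)/2$. For $\eps>0$ put $\mu:=\eps+(1-\eps)u$ on $Q$. We will show that, for $\eps$ small, there is a convex set $M\subseteq Q$ which satisfies \eqref{order} and
\begin{equation}\label{smooth}
P(M)\leq\int|\nabla u|\,\rho^{1-n}dx+C\int u(1-u)\,dV+C\eps\,,
\end{equation}
where $C$ does not depend on $u$ or $\eps$.

Let us check that this implies the theorem. Let $u$ run through mollifications of $\chi_E$, and let $\eps\to0$. The right side of \eqref{smooth} tends to $P(E)$. A subsequence of the convex sets converges in $L^1$ to a convex set $M$ with $P(M)\leq P(E)$ and
\[
\int_M\psi\,d\tV\leq\int_E\psi\,d\tV\quad\text{for every continuous convex $\psi$ on $Q$}.
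\]
The choices $\psi=\pm\tau$ give $V(M)=V(E)$, and the choice $\psi=\dist(\cdot,K)$ gives $M\subseteq K$. If $g$ is a $p$-convex potential, then $\tau g$ is a uniform limit on $K$ of maxima of finitely many affine functions. Hence $\int_Mg\,dV\leq\int_Eg\,dV$. If $\tau g$ is strictly convex and equality holds, then the vectors given by Theorem~\ref{strassen} satisfy $X=Y$, so $M=E$.

\step{II}{Construction of $M$.}
Let $\mathcal W$ be the class of functions $w=|x|^2/2+v$ with $v$ convex on $\inte Q$. Let $\mathcal W_k$ be the subclass in which $v$ is the maximum of at most $k$ affine functions. Consider
\[
\mathcal G(w):=\int_Q\big[\mu w_++(1-\mu)w_-\big]\,d\tV=\int_Q(\mu w+w_-)\,d\tV .
\]
A bound on $\mathcal G$ bounds $\int_Qw_+$, and hence it bounds the convex function $w$ from above locally in $\inte Q$. It also bounds $\int_{Q\setminus K_1}w_-$, which rules out convergence to $-\infty$. So the sublevel sets of $\mathcal G$ are compact for locally uniform convergence, and $\mathcal G$ is lower semicontinuous by Fatou's lemma. Each class $\mathcal W_k$ is closed, so it contains a minimizer $w_k$ of $\mathcal G$. Every convex function is an increasing limit of maxima of finitely many of its tangent planes, so $\mathcal G(w_k)\to\inf_{\mathcal W}\mathcal G$. Along a subsequence, $w_k$ converges to a minimizer $w=|x|^2/2+v$ in $\mathcal W$. We set
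\[
M:=\{w<0\}\,,\qquad M_k:=\{w_k<0\}\,.
\]

The level sets of $w$ and of $w_k$ are null. Differentiating $\mathcal G(w+t\psi)$ at $t=0^+$, for $\psi$ convex, gives \eqref{order}. Differentiating $\mathcal G(w+tv)$, which is admissible for $|t|<1$, gives equality for $\psi=v$. Adding constants to $w$ and to $w_k$ gives $\tV(M)=\tV(M_k)=\int_Q\mu\,d\tV$. Hence these convex sets contain balls of a radius $r_0>0$ which depends only on $Q$ and $V(E)$.

By \eqref{order}, $\int_M\dist(\cdot,K_1)\,d\tV\leq C\eps$. Since $M$ is convex and contains a ball of radius $r_0$, it lies in an arbitrarily small neighborhood of $K_1$ when $\eps$ is small. In particular $\overline M\subseteq\inte Q$, and Lemma~\ref{wall} applies.

\step{III}{Summing over the cells.}
Write $w_k=|x|^2/2+\max_i\ell_i$, where the $\ell_i$ are distinct and each of them is the largest on a convex body $C_i\subseteq Q$. We have $M_k\cap C_i=B_i\cap C_i$ up to null sets, where $B_i:=\{|x|^2/2+\ell_i<0\}$ is a ball containing $M_k$. Since $\tau$ is affine, we may replace $\ell_i$ by $\ell_i+t\tau$. Differentiating $\mathcal G$ at $t=0$, we obtain
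\[
V(B_i\cap C_i)=\int_{C_i}\mu\,dV\,.
\]
So Lemma~\ref{cell} applies in every cell. Add the inequalities \eqref{cellineq} and let $k\to\infty$. We have $w_k\to w$ and $\nabla w_k\to\nabla w$ almost everywhere, so the fields \eqref{zd} associated with $w_k$ converge boundedly to those associated with $w$. Therefore
\begin{equation}\label{sum}
\int_Q\Big[\rho\,\big(|\nabla u|+z\cdot\nabla u\big)+(u-\chi_M)(d-\Lambda)+2\Lambda u(1-u)\Big]dV\geq0\,.
\end{equation}

\step{IV}{Proof of \eqref{smooth}.}
By the definition of $\omega$, we have $\int(\rho\,z\cdot\nabla u+ud)\,dV=-\int u\,d\omega$. By \eqref{order} with $\psi=\tau$, we have $V(M)-\int u\,dV\leq\eps V(Q)$. Finally $u\geq\mu-\eps$. Hence \eqref{sum} and Lemma~\ref{wall} give
\[
\int|\nabla u|\,\rho^{1-n}dx+2\Lambda\int u(1-u)\,dV+C\eps\ \geq\ \int_Md\,dV+\omega(M)\,.
\]
It remains to identify the right side, which is the measure of $M$ for $\mdiv(\rho^{1-n}z)$. Test this measure with $\min\{1,w_-/\delta\}$. Since $z\cdot\nabla w=|z|\,|\nabla w|$, the coarea formula gives
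\[
\int_Md\,dV+\omega(M)=\lim_{\delta\to0}\frac1\delta\int_{-\delta}^0\int_{\{w=t\}}|z|\,\rho^{1-n}\,d\Hau^{n-1}\,dt\,.
\]
Here $|z|^2=1+2w/R^2$ tends to $1$ uniformly, and the convex sets $\{w<t\}$ increase to $M$ as $t\uparrow0$. So the limit equals $P(M)$, and the proof is complete.
\end{proof}

\section{Some examples}\label{sec:ex}

We begin with the non-convex Euclidean domains to which our results apply.

\begin{example}[Crescents]
Let $B_0\subseteq\R^n$ be a closed ball and let $p\notin B_0$. Remove from $B_0$ any family of open balls or open half-spaces, each of which contains $p$, and assume that the remaining set $K$ has non-empty interior. The inversion about $p$ maps $B_0$ to a ball. It also maps the complement of each removed set, completed with the point at infinity, to a ball. Hence $K$ is a $p$-convex body. The simplest case is a crescent $K=B_0\setminus B_1$, where $B_1$ is an open ball not contained in $B_0$.

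By Theorems~\ref{iso} and~\ref{unique}, $K$ has a unique Cheeger set, which is the inverse of a convex body. For every volume it has an isoperimetric set of the same kind, which is in particular homeomorphic to a ball. If $K$ is not convex, these sets cannot be convex when their volume is close to $V(K)$.
\end{example}

Some assumption on the container is needed for these conclusions.

\begin{example}[Two rooms, \cite{KLR}]
Two congruent squares joined by a thin corridor form a simply connected domain with two disjoint Cheeger sets; see also \cite[Section~4]{LP}. Its maximal Cheeger set is disconnected. By Theorem~\ref{iso}, the closure of this domain is not $p$-convex for any $p$.
\end{example}

The last example shows that, unlike on the sphere, geodesic convexity is not inherited in hyperbolic space. Distances and areas here are the hyperbolic ones.

\begin{example}[A convex dumbbell]
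Let $D_1,D_2\subseteq\Hy^2$ be closed discs of the same area $A>2\pi$, at distance $L$ from each other, and let $K$ be their geodesic convex hull. The set $K\setminus(D_1\cup D_2)$ lies in a geodesic quadrilateral, so its area is less than $2\pi$. Hence every subset of $K$ with area $2A$ meets both discs. If such a subset is convex, its perimeter is at least $2L$. On the other hand, $D_1\cup D_2$ has area $2A$, and its perimeter does not depend on $L$. For $L$ large, no isoperimetric set of area $2A$ in $K$ is convex.
\end{example}

\appendix

\section{Proof of the limit formula used in Lemma~\ref{wall}}

\begin{lemma}\label{limit}
Let $v$ be convex and Lipschitz on $\R^n$, let $\alpha\geq0$ be continuous on $\R^n$, and let $e$ be a unit vector. Let $\theta$ be positive and continuous on an open set $O$. At the points $y\in O$ where $v$ is differentiable, put $q=\nabla v(y)$ and
\[
\Psi_t(y):=\sup_{q'}\ \bar\alpha(q,q')\,(\ell_{q'}-\ell_q)\big(y+t\theta(y)e\big)\,.
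\]
As $t\to0$, the measures $2t^{-2}\Psi_t\,dy$ converge weakly in $O$ to $\theta^2\,\tilde\alpha\;\de_{ee}v$, where $\tilde\alpha(\xi)$ is the average of $\alpha$ on $\de v(\xi)$.
\end{lemma}

\begin{proof}
Let $y':=y+t\theta(y)e$, and let $b_t(y):=v(y')-\ell_q(y')$, which is the same supremum without the weight $\bar\alpha$. The ratio $r_t:=\Psi_t/b_t$ is bounded; we set it to $0$ where $b_t=0$. Write $b_t$ by Taylor's formula on the lines parallel to $e$. Fubini's theorem then gives, for $\zeta\in C_c(O)$ and $t$ small,
\[
t^{-2}\int\zeta\Psi_t\,dy=\int\!\!\int_0^\infty\big(\theta(y)-s\big)_+\,\zeta(y)\,r_t(y)\,ds\;\de_{ee}v(d\xi)\,,\qquad y=\xi-tse\,.
\]
The same formula holds for $b_t$ in place of $\Psi_t$, without the factor $r_t$. So, along any sequence $t\to0$ and for almost every $(\xi,s)$ with $0<s<\theta(\xi)$, the points $y$ are eventually differentiability points with $b_t(y)>0$. By dominated convergence it suffices to prove that $r_t(y)\to\tilde\alpha(\xi)$ for these pairs.

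Only slopes $q'$ with $\ell_{q'}(y')\geq\ell_q(y')$ matter in the supremum. Since $\ell_q(y')\to v(\xi)$, all limit points of such slopes belong to $\de v(\xi)$, and the same is true for $q$. If $\de v(\xi)$ is a single point, it follows that $\bar\alpha(q,q')\to\tilde\alpha(\xi)$ uniformly over these slopes, and we are done.

Otherwise we may assume that $\de v(\xi)=[q^-,q^+]$ with $j:=(q^+-q^-)\cdot e>0$, because the jump points with $j=0$ are negligible for $\de_{ee}v$. Then $q\to q^-$, and
\[
0\leq v(\xi)-\ell_q(\xi)\leq(q^--q)\cdot(\xi-y)=o(t)\,.
\]
Moreover $y'=\xi+t(\theta(\xi)-s+o(1))e$, so that $b_t(y)=t(\theta(\xi)-s)j+o(t)$. Suppose that $q'\to q^-+\lambda(q^+-q^-)$, with $0\leq\lambda\leq1$. From $\ell_{q'}(\xi)\leq v(\xi)$ we get
\[
(\ell_{q'}-\ell_q)(y')\leq t(\theta(\xi)-s)\lambda j+o(t)\,,
\]
and equality holds for $q'=q^+$. Finally,
\[
\lambda\,\bar\alpha(q,q')\longrightarrow\int_0^\lambda\alpha\big(q^-+\iota(q^+-q^-)\big)\,d\iota\leq\tilde\alpha(\xi)\,,
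\]
again with equality for $q'=q^+$. Hence $r_t(y)\to\tilde\alpha(\xi)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} G.~Alberti, L.~Ambrosio, \emph{A geometrical approach to monotone functions in $\R^n$}, Math. Z. \textbf{230} (1999), 259--316.

\bibitem{AC} F.~Alter, V.~Caselles, \emph{Uniqueness of the Cheeger set of a convex body}, Nonlinear Anal. \textbf{70} (2009), 32--44.

\bibitem{ACC} F.~Alter, V.~Caselles, A.~Chambolle, \emph{A characterization of convex calibrable sets in $\R^N$}, Math. Ann. \textbf{332} (2005), 329--366.

\bibitem{AFP} L.~Ambrosio, N.~Fusco, D.~Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{BDG} I.~Bagagiolo, G.~De~Philippis, M.~Goldman, \emph{Uniqueness and convexity of liquid drops in the large mass regime}, arXiv:2612.16779.

\bibitem{BP} V.~Bobkov, E.~Parini, \emph{On the Cheeger problem for rotationally invariant domains}, arXiv:1907.10474.

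\bibitem{DPG} G.~De~Philippis, M.~Goldman, \emph{A two-point function approach to connectedness of drops in convex potentials}, arXiv:1809.01513.

\bibitem{DSS} L.~D\"umbgen, R.~Samworth, D.~Schuhmacher, \emph{Approximation by log-concave distributions, with applications to regression}, Ann. Statist. \textbf{39} (2011), 702--730.

\bibitem{FM} A.~Figalli, F.~Maggi, \emph{On the shape of liquid drops and crystals in the small mass regime}, Arch. Ration. Mech. Anal. \textbf{201} (2011), 143--207.

\bibitem{KLR} B.~Kawohl, T.~Lachand-Robert, \emph{Characterization of Cheeger sets for convex subsets of the plane}, Pacific J. Math. \textbf{225} (2006), 103--118.

\bibitem{KST} G.~Khan, S.~Saha, M.~Tuerkoen, \emph{Concavity properties of solutions of elliptic equations under conformal deformations}, arXiv:2403.03200.

\bibitem{KM} R.~Koenker, I.~Mizera, \emph{Quasi-concave density estimation}, Ann. Statist. \textbf{38} (2010), 2998--3027.

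\bibitem{KLV} D.~Krej\v{c}i\v{r}\'{\i}k, G.~P.~Leonardi, P.~Vlachopulos, \emph{The Cheeger constant of curved tubes}, arXiv:1811.12095.

\bibitem{LNS} G.~P.~Leonardi, R.~Neumayer, G.~Saracco, \emph{The Cheeger constant of a Jordan domain without necks}, arXiv:1704.07253.

\bibitem{LP} G.~P.~Leonardi, A.~Pratelli, \emph{On the Cheeger sets in strips and non-convex domains}, arXiv:1409.1376.

\bibitem{LS} G.~P.~Leonardi, G.~Saracco, \emph{The isoperimetric problem in $2$d domains without necks}, arXiv:2108.10762.

\bibitem{LoSi} L.~Lov\'asz, M.~Simonovits, \emph{Random walks in a convex body and an improved volume algorithm}, Random Structures Algorithms \textbf{4} (1993), 359--412.

\bibitem{McC} R.~J.~McCann, \emph{Equilibrium shapes for planar crystals in an external field}, Comm. Math. Phys. \textbf{195} (1998), 699--723.

\bibitem{St} V.~Strassen, \emph{The existence of probability measures with given marginals}, Ann. Math. Statist. \textbf{36} (1965), 423--439.

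\bibitem{SZ} E.~Stredulinsky, W.~P.~Ziemer, \emph{Area minimizing sets subject to a volume constraint in a convex set}, J. Geom. Anal. \textbf{7} (1997), 653--677.

\bibitem{Vl} P.~Vlachopulos, \emph{The Cheeger constant of curved tubes in real space forms}, arXiv:2608.18176.

\end{thebibliography}

\end{document}
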